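\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\subseteq}

\begin{document}

\title[Infinite towers with prescribed class group]{Infinite $p$-class field towers with prescribed class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
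The $p$-class field tower of a number field is finite if the $p$-class group is cyclic or, by a theorem of Taussky, if it is the Klein four-group. We prove that no other class group forces the tower to terminate: every remaining finite abelian $p$-group is the $p$-class group of infinitely many totally real fields with infinite $p$-class field tower. This follows from a counterpart for infinite towers of Ozaki's realization theorem. Namely, any finite minimal presentation of a pro-$p$ group becomes a presentation of a $p$-class tower group after a perturbation of arbitrarily small Golod--Shafarevich weight.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

In \cite{ozaki}, Ozaki proves that every finite $p$-group is the Galois group $G(K)$ of the $p$-class field tower
\[ K = K^{(0)} \con K^{(1)} \con K^{(2)} \con \cdots \]
of some number field $K$. The theorem has been made effective by Hajir--Maire--Ramakrishna \cite{hmr:ozaki}, and their bound on the degree of $K$ has recently been lowered by Kim \cite{kim}. These constructions reach infinite pro-$p$ groups only in the limit, where the base field has infinite degree over $\Q$. They do not say how an infinite tower over a number field can begin.

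The first step of the tower already raises a classical problem. If the $p$-class group $A \simeq \Gal(K^{(1)}/K)$ is cyclic, then the tower stops at $K^{(1)}$, and Taussky \cite{taussky} showed in 1937 that it stops at $K^{(2)}$ if $A \simeq (\Z/2)^2$. Is there any other $A$ that forces the tower to stop? The related question of Taussky on finite $p$-groups, recorded by Magnus \cite{magnus}, was answered by It\^o \cite{ito}, Hobby \cite{hobby} and Serre \cite{serre}: for all other $A$, the groups with abelianization $A$ have unbounded derived length. Together with Ozaki's theorem, this gives long towers, but finite ones.

Infinite towers, for their part, come from the theorem of Golod and Shafarevich \cite{gs}, which in its usual form needs the rank of $A$ to be large compared with the square root of the unit rank. Koch and Venkov \cite{kv} showed that rank three is enough when $K$ is imaginary quadratic and $p$ is odd, but it is not known which groups $A$ occur for such fields. In rank two there are examples for $p = 2$ (see the introduction of \cite{bls}), and Ahlqvist and Carlson \cite{ac} have found imaginary quadratic examples for particular odd primes by computing Massey products. We know of no earlier method that gives an infinite tower for an arbitrary $p$ and an arbitrary prescribed $A$.

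We solve this problem for all $p$ and $A$. \emph{A finite abelian $p$-group is the $p$-class group of a number field with infinite $p$-class field tower if and only if it is neither cyclic nor isomorphic to $(\Z/2)^2$} (Corollary \ref{classification}).

The solution rests on a statement about presentations, Theorem \ref{main}, which is our main result. Take any finite minimal presentation $\langle x_1,\ldots,x_d \mid r_1,\ldots,r_m \rangle$ of a pro-$p$ group $\Gamma \neq 1$, and real numbers $0 < t < 1$ and $\eps > 0$. We find a totally real field $K$ such that
\begin{equation} \label{perturbed}
G(K) \simeq \langle x_1,\ldots,x_d \mid r_1u_1,\ldots,r_mu_m,u_{m+1},\ldots,u_M \rangle ,
\end{equation}
where, writing $\deg$ for depth in the Zassenhaus filtration,
\begin{equation} \label{weight}
\sum_{j=1}^M t^{\deg u_j} < \eps .
\end{equation}
Ozaki's theorem makes each term of (\ref{weight}) small, but it is the sum that enters the Golod--Shafarevich inequality. It follows that if $\Gamma$ has an open Golod--Shafarevich subgroup, then there are infinite tower groups that agree with $\Gamma$ to any given depth (Corollary \ref{approximation}).

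We start from a finite tower and make a sequence of cyclic base changes of degree $p$. Each of them at most multiplies the degree of the field by $p$, while it nearly doubles the depth up to which the number of relations is under control. Since $p^i t^{2^i}$ is summable, the total weight stays small.

Sections \ref{notation}, \ref{groups} and \ref{arithmetic} contain the preliminaries. The base change is constructed in Section \ref{extension}, and its effect on the tower group is determined in Sections \ref{inflation} and \ref{relations}. The applications are in Section \ref{cors}.

\section{Notation and conventions} \label{notation}

We fix a prime $p$, which may be $2$. Subgroups of profinite groups are closed, homomorphisms and cochains are continuous, and presentations are pro-$p$ presentations. We abbreviate $H^i(G,\Fp)$ to $H^i(G)$ and put $d(G) = \dim H^1(G)$. The dual of an $\Fp$-vector space $V$ is $V^\vee$, and $G^{(i)}$ is the $i$th derived subgroup of $G$.

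Let $G$ be a finitely generated pro-$p$ group and $I_G$ the augmentation ideal of $\Fp[[G]]$. The Zassenhaus filtration is given by $D_nG = \{g \in G \mid g - 1 \in I_G^n\}$. These subgroups are open and normal, $D_2G$ is the Frattini subgroup, and
\[ [D_iG,D_jG] \con D_{i+j}G, \qquad (D_iG)^p \con D_{pi}G .\]
A surjection $G \ra H$ maps $D_nG$ onto $D_nH$.

By $F$ we mean the free pro-$p$ group on $x_1,\ldots,x_d$, with $d \geq 1$. We write $F_n$ for $D_nF$, and put $F_\infty = 1$. For $u \in F$, $\deg u$ is the largest $n \leq \infty$ with $u \in F_n$, and we let $t^\infty = 0$. A presentation $F \ra G$ is \emph{minimal} if its kernel lies in $F_2$.

A pro-$p$ group is \emph{Golod--Shafarevich} if it has a presentation $\langle X \mid \mathcal{S} \rangle$, with $X$ finite but not necessarily minimal, such that
\[ 1 - |X|t + \sum_{r \in \mathcal{S}} t^{\deg r} < 0 \]
for some $t \in (0,1)$. Such a group is infinite, by the theorem of Golod, Shafarevich and Vinberg \cite[Section 3.1]{ershov}. A group with an open Golod--Shafarevich subgroup is \emph{virtually Golod--Shafarevich}.

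A real place that becomes complex is counted as ramified, and the inertia group at an infinite place is the decomposition group. Thus $K^{(i+1)}$ is the maximal unramified abelian $p$-extension of $K^{(i)}$, and $G(K)$ is the Galois group over $K$ of $K^{(\infty)} = \bigcup_i K^{(i)}$. A finite prime is \emph{tame} if its norm is congruent to $1$ modulo $p$. We call a finite extension \emph{admissible} if it is a succession of cyclic extensions of degree $p$, each ramified only at tame primes. An admissible extension of $\Q$ is totally real.

We use Ozaki's theorem in the form proved in \cite{hmr:ozaki}.

\begin{theorem}[Ozaki; Hajir--Maire--Ramakrishna] \label{ozaki}
Let $k$ be a number field of class number prime to $p$, and $Q$ a finite $p$-group. There are infinitely many admissible extensions $K/k$ with $G(K) \simeq Q$.
\end{theorem}

\section{Presentations of pro-$p$ groups} \label{groups}

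For a normal subgroup $R$ of $F$, put $R^* = R^p[R,F]$. By Nakayama's Lemma, a subset of $R$ generates it as a normal subgroup of $F$ if and only if it generates $R/R^*$. The exact sequence
\begin{equation} \label{five term}
0 \ra H^1(F/R) \ra H^1(F) \ra \Hom(R/R^*,\Fp) \ra H^2(F/R) \ra 0
\end{equation}
is natural in $R$. When $R \con F_2$, we use it to identify $H^2(F/R)$ with $\Hom(R/R^*,\Fp)$; see \cite[Ch. III, Section 9]{nsw}.

\begin{definition}
For $n \leq \infty$, let $\nu_n(R)$ be the least number of generators of $RF_n/F_n$ as a normal subgroup of $F/F_n$, so that
\[ \nu_n(R) = \dim R/(R \cap F_n)R^* .\]
\end{definition}

\begin{lemma} \label{adapted}
Let $R$ be normally generated in $F$ by $r_1,\ldots,r_m$, and let $n_0 < \cdots < n_l < n_{l+1} = \infty$. Suppose that $R'$ is normal in $F$, that $\nu_\infty(R')$ is finite, and that $R'F_{n_0} = RF_{n_0}$. Then $R'$ is normally generated by elements $r_1u_1,\ldots,r_mu_m$ with $u_j \in F_{n_0}$, together with at most $\nu_{n_{i+1}}(R')$ elements of $F_{n_i}$ for each $i = 0,\ldots,l$.
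\end{lemma}

\begin{proof}
Choose $u_j \in F_{n_0}$ with $r_ju_j \in R'$, and filter $R'/R'^*$ by the images $M_i$ of the subgroups $R' \cap F_{n_i}$. The $r_ju_j$ normally generate $R'F_{n_0}/F_{n_0}$, so they span the quotient by $M_0$. The dimension of $M_i/M_{i+1}$ is at most the codimension of $M_{i+1}$, which is $\nu_{n_{i+1}}(R')$. Lift a basis of each $M_i/M_{i+1}$ to $R' \cap F_{n_i}$ and apply Nakayama's Lemma.
\end{proof}

\begin{lemma} \label{compare}
If $G$ is a finitely generated pro-$p$ group and $N$ is an open normal subgroup of index $q$, then $D_{qn}G \con D_nN$ for all $n \geq 1$.
\end{lemma}

\begin{proof}
The ideal $I_{G/N}$ is nilpotent and has dimension $q-1$, so its $q$th power is zero. Hence $I_G^{qn} \con I_N^n\Fp[[G]]$. An element $g$ of $D_{qn}G$ therefore lies in $N$, and $g - 1 \in I_N^n\Fp[[G]] \cap \Fp[[N]]$. This intersection is $I_N^n$, because $\Fp[[G]]$ is free over $\Fp[[N]]$ on a set of coset representatives containing $1$.
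\end{proof}

The next lemma is a standard property of Andreadakis's filtration of an automorphism group \cite{andreadakis}, in its mod $p$ form.

\begin{lemma} \label{automorphism}
Let $n \geq 2$, and define an automorphism $\varphi$ of $F$ by $\varphi(x_j) = x_jf_j$, where $f_j \in F_n$. Then $F_n/F_{2n-1}$ is elementary abelian, $\varphi$ acts trivially on it, and $\varphi^p$ acts trivially on $F/F_{2n-1}$.
\end{lemma}

\begin{proof}
The map $\varphi$ is an automorphism because it is the identity modulo $F_2$. The first assertion holds because $F_n^p[F_n,F_n] \con F_{2n}$. In $\Fp[[F]]$, $\varphi$ fixes each $x_j - 1$ modulo $I_F^n$, so it fixes any product of at least $n$ such elements modulo $I_F^{2n-1}$. This proves the second assertion. It follows that $\varphi^i(x_j) \equiv x_jf_j^i$ modulo $F_{2n-1}$ for all $i \geq 0$, which gives the third.
\end{proof}

\subsection{Perturbations}

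\begin{definition}
Let $0 < t < 1$ and $\eps > 0$. A \emph{$(t,\eps)$-perturbation} of the presentation $\langle x_1,\ldots,x_d \mid r_1,\ldots,r_m \rangle$ is a group presented as on the right of (\ref{perturbed}), for some $M \geq m$ and some $u_1,\ldots,u_M \in F$ satisfying (\ref{weight}).
\end{definition}

It is well known that the Golod--Shafarevich property survives the addition of deep relations; see \cite{ershov}, and \cite{hmr:cutting} for arithmetic applications. We need a version for open subgroups in which the old relations also move.

\begin{lemma} \label{open}
Suppose that $\Gamma = \langle x_1,\ldots,x_d \mid r_1,\ldots,r_m \rangle$ is virtually Golod--Shafarevich. Then there are $t$ and $\eps$ such that every $(t,\eps)$-perturbation of this presentation is virtually Golod--Shafarevich.
\end{lemma}

\begin{proof}
Write $\Gamma = F/R$, let $H = E/R$ be an open Golod--Shafarevich subgroup, and let $q$ be the index in $F$ of the normal core of $E$. By Lemma \ref{compare}, $F_{qi} \con D_iE$ for all $i$. Choose a presentation $H = \langle Y \mid \mathcal{S} \rangle = F_Y/J$, with $F_Y$ free on $Y$, and $z \in (0,1)$ such that
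\[ 1 - |Y|z + \sum_{r \in \mathcal{S}} z^{\deg r} = -\eta < 0 .\]
Since $H$ is finitely presented, we may shrink $\mathcal{S}$ to a finite set not containing $1$. Put $B = |Y| + qm$, and take $n \geq 2$ greater than the degree of every element of $\mathcal{S}$ and such that $Bz^n < \eta/2$. We set
\[ t = z^{1/q}, \qquad \eps = \min\left(t^{qn},\frac{\eta z}{2q}\right) .\]

Let $u_1,\ldots,u_M$ satisfy (\ref{weight}), so that they all lie in $F_{qn}$. Let $R'$ be the normal closure in $F$ of $r_1u_1,\ldots,r_mu_m$, and put $H' = E/R'$. We have $R'F_{qn} = RF_{qn}$, and so $H'/D_nH' = H/D_nH$. Consequently, a lift $F_Y \ra E$ of $F_Y \ra H$ induces a surjection $F_Y \ra H'$, whose kernel $J'$ satisfies $J'D_nF_Y = JD_nF_Y$.

As a normal subgroup of the free group $E$, $R'$ has at most $qm$ generators. Applying (\ref{five term}) first to $E$ and then to $F_Y$, we get $\dim H^2(H') \leq qm$ and $\nu_\infty(J') \leq B$. By Lemma \ref{adapted} with $l = 0$, $H'$ has a presentation on $Y$ with one relator of degree $\deg r$ for each $r \in \mathcal{S}$, and at most $B$ further relators, all of degree at least $n$.

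The image of $E$ in the perturbed group is open, and is obtained from $H'$ by killing at most $q$ conjugates of each $u_j$ with $j > m$. The image in $H'$ of such a conjugate lifts to an element of $F_Y$ of degree at least $\lfloor (\deg u_j)/q \rfloor$. The Golod--Shafarevich series of the resulting presentation, evaluated at $z$, is therefore at most
\[ -\eta + Bz^n + qz^{-1}\sum_{j > m} t^{\deg u_j} < 0 . \qedhere \]
\end{proof}

\section{The groups $G_S$ and $V_S$} \label{arithmetic}

Let $K$ be a number field and $S$ a finite set of tame primes of $K$. We write $G_S$ for the Galois group of the maximal $p$-extension of $K$ unramified outside $S$, so that $G_\emptyset = G(K)$. The absolute Galois groups of $K$ and $K_v$ will be $\Gal_K$ and $\Gal_v$. Let $U_v$ be the group of units of $K_v$ if $v$ is finite, and $K_v^\times$ if $v$ is infinite. Put
\[ V = \{a \in K^\times \mid a \in U_vK_v^{\times p} \text{ for all } v\}/K^{\times p} ,\]
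and let $V_S$ be the subspace of elements that are $p$th powers in $K_v$ for all $v \in S$. Since $V$ is an extension of the $p$-torsion of the class group by the units modulo $p$th powers,
\begin{equation} \label{dim V}
\dim V \leq d(G(K)) + [K:\Q] .
\end{equation}

By class field theory, $\Gal_K^{\mathrm{ab}}/p$ is the quotient of the idele group by $K^\times$ and the $p$th powers. This gives an exact sequence
\begin{equation} \label{ideles}
V \ra \prod_v U_v/U_v^p \ra \Gal_K^{\mathrm{ab}}/p ,
\end{equation}
and, after dividing out the factors with $v \notin S$, an exact sequence
\begin{equation} \label{generators}
V \ra \bigoplus_{v \in S} U_v/U_v^p \ra G_S/D_2G_S \ra G_\emptyset/D_2G_\emptyset \ra 0 .
\end{equation}

Let $\Sh_S$ be the kernel of $H^2(G_S) \ra \bigoplus_{v \in S} H^2(\Gal_v)$. The following is due to Shafarevich and Koch \cite[Theorem 11.3]{koch}; see also \cite[Section 2.3]{hmr:ozaki}. We recall the proof, since we rely on the compatibility with inflation.

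\begin{lemma} \label{theta}
There are injective linear maps $\theta_S : \Sh_S \ra V_S^\vee$ with the following property. If $w \in H^2(G_\emptyset) = \Sh_\emptyset$, then the inflation of $w$ to $G_S$ lies in $\Sh_S$, and its image under $\theta_S$ is the restriction of $\theta_\emptyset(w)$ to $V_S$.
\end{lemma}

\begin{proof}
Represent $w \in \Sh_S$ by a normalized cocycle $c$ on $G_S$. For each place $v$, choose a $1$-cochain $f_v$ on $\Gal_v$ whose coboundary is the pullback of $c$. We take $f_v = 0$ if $v$ is infinite. If $v \notin S$ is finite, we take $f_v$ to factor through the unramified quotient $\widehat{\Z}$, as we may because $H^2(\widehat{\Z}) = 0$.

The map $H^2(\Gal_K) \ra \prod_v H^2(\Gal_v)$ is injective, by the Hasse principle for the Brauer group of $K(\mu_p)$. So $c$ is the coboundary of a cochain $f$ on $\Gal_K$. The differences $\chi_v = f|_{\Gal_v} - f_v$ are characters, almost all unramified, and we view them as characters of the groups $K_v^\times$. For $a \in V_S$, set
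\[ \theta_S(w)(a) = \sum_v \chi_v(a) .\]
Another choice of $f$ differs by a global character, which does not affect the sum, by reciprocity. Another choice of $f_v$ differs by a character that kills $V_S$. A change of $c$ by a coboundary can be absorbed into $f$ and the $f_v$ simultaneously. Thus $\theta_S$ is well defined and linear. For a class inflated from $G_\emptyset$ we can use the same cochains for $S$ as for $\emptyset$, and the compatibility follows.

Suppose that $\theta_S(w) = 0$. By (\ref{ideles}), the character $\sum_{v \notin S} \chi_v$ of the compact group $\prod_{v \notin S} U_v/U_v^p$ factors through the image of this group in $\Gal_K^{\mathrm{ab}}/p$. It therefore extends to a character of $\Gal_K$. After subtracting this character, we may assume that $f$ vanishes on the inertia group at each $v \notin S$. Now $f$ defines a lift of $\Gal_K \ra G_S$ to the central extension of $G_S$ given by $c$. This lift is unramified outside $S$, so it factors through $G_S$, and $w = 0$.
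\end{proof}

\section{The extension $K'/K$} \label{extension}

\subsection{Standing assumptions} \label{standing}

From here to the end of Section \ref{sec: doubling}, $K$ is a number field, $G = G(K)$, and $\pi : F \ra G$ is a minimal presentation with kernel $R$. We fix an integer $n \geq 2$ and put $b = \nu_n(R)$. Let
\[ W \con H^2(G) = \Hom(R/R^*,\Fp) \]
be the subspace of homomorphisms that vanish on $R \cap F_n$. It has dimension $b$. Until Proposition \ref{doubling}, where the condition is dropped, we also assume that
\begin{equation} \label{enough units}
\dim V \geq b + 2d .
\end{equation}

\subsection{The ramified primes}

We select the primes through their Frobenius elements in the governing field $K(\mu_p,V^{1/p})$, in the manner of Gras--Munnier \cite{gm}. The set $S$ below may be very large, but all except $d+1$ of its members split completely in the fixed field of $D_nG$. Ramified primes that split in a class field were used to construct infinite towers by Schoof \cite{schoof}.

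\begin{lemma} \label{primes}
There are a set $S = \{v_0,\ldots,v_s\}$ of tame primes of $K$, with $s \geq d$, and a place of $\overline{\Q}$ above each $v_i$, such that:
\begin{enumerate}
\item[(i)] the Frobenius elements of $v_1,\ldots,v_d$ generate $G$, and those of $v_{d+1},\ldots,v_s$ lie in $D_nG$;
\item[(ii)] $\dim V_S = b$, and inflation $W \ra H^2(G_S)$ is injective;
\item[(iii)] $d(G_S) = d+1$, and there is a cyclic extension $K'/K$ of degree $p$ whose ramified places are exactly those in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the fixed field of $D_nG$, and let $\Omega = K(\mu_p,V^{1/p})$. Since $[K(\mu_p):K]$ is prime to $p$, Kummer theory and a choice of primitive $p$th root of unity identify $\Gal(\Omega/K(\mu_p))$ with $V^\vee$. For the same reason,
\[ \Delta = \Gal(L\Omega/K(\mu_p)) \con G/D_nG \times V^\vee \]
projects onto both factors. Put $Z_0 = \{\lambda \in V^\vee \mid (1,\lambda) \in \Delta\}$.

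For $1 \leq j \leq d$, take $g_j = (\overline{\pi(x_j)},\lambda_j) \in \Delta$. Here $\lambda_j$ is free to vary in a coset of $Z_0$. However the $g_j$ are chosen, they generate $\Delta$ modulo $Z_0$, so that
\begin{equation} \label{span}
V^\vee = Z_0 + \langle \lambda_1,\ldots,\lambda_d \rangle .
\end{equation}
In particular $\dim Z_0 \geq b + d$, by (\ref{enough units}). We can therefore choose the $\lambda_j$ in turn so that $\lambda_j$ lies outside $\theta_\emptyset(W) + \langle \lambda_1,\ldots,\lambda_{j-1} \rangle$, a space of dimension less than $b + d$. By (\ref{span}), we can then add elements $\lambda_{d+1},\ldots,\lambda_s$ of $Z_0$ to obtain a basis of a complement $Z$ to $\theta_\emptyset(W)$ in $V^\vee$. Put $g_i = (1,\lambda_i)$ for $d < i \leq s$, and $g_0 = g_1 \cdots g_s$. The second component of $g_0$ is $\lambda_0 = \lambda_1 + \cdots + \lambda_s$.

By Chebotarev's theorem for $L\Omega/K$, there are distinct primes $v_0,\ldots,v_s$, not dividing $p$ and unramified in $L\Omega$, such that $g_i$ is the Frobenius element at a place above $v_i$. They split in $K(\mu_p)$, so they are tame. Since $n \geq 2$, they satisfy (i).

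An element of $V$ is a $p$th power in $K_{v_i}$ if and only if it is killed by $\lambda_i$. Hence $V_S$ is the annihilator of $Z$, and has dimension $b$. If $w \in W$ inflates to zero in $H^2(G_S)$, then $\theta_\emptyset(w) \in Z$ by Lemma \ref{theta}, so $w = 0$. This proves (ii).

Finally, we may identify each $U_{v_i}/U_{v_i}^p$ with $\Fp$ in such a way that the first map in (\ref{generators}) is $(\lambda_0,\ldots,\lambda_s)$. Its image is the hyperplane $z_0 = z_1 + \cdots + z_s$, which contains no coordinate axis. Thus the kernel of $G_S/D_2G_S \ra G/D_2G$ has order $p$, and is the image of the inertia group at each $v_i$. Any character $G_S \ra \Fp$ that is non-zero on this kernel cuts out a field $K'$ as in (iii).
\end{proof}

\subsection{Local splittings} \label{splittings}

Fix $S$ and $K'$ as in Lemma \ref{primes}, and put
\[ G' = G(K'), \qquad \cG = \Gal(K'^{(\infty)}/K) .\]
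There are natural surjections $G_S \ra \cG \ra G$. The inertia group in $\cG$ at the chosen place above $v_i$ maps isomorphically onto $\Gal(K'/K)$. Let $\tau_i$ be its generator above a fixed generator of $\Gal(K'/K)$, and write $\tau = \tau_0$. Then $\cG = G' \rtimes \langle \tau \rangle$. The $\tau_i$ have trivial image in $G$, so $G' \ra G$ is surjective, and its kernel $N$ contains the elements
\[ c_i = \tau\tau_i^{-1} .\]
These elements compare the splitting of $\cG \ra \Gal(K'/K)$ at $v_i$ with the one at $v_0$. Their abelian counterparts are familiar from Iwasawa theory, and are used by Buckingham \cite[Sections 5 and 8]{buckingham} to describe the kernel of the norm on $S$-class groups.

Since $v_i$ is tame, $\Gal_{v_i} \ra \cG$ factors through a quotient $\Z_p \times \Z/p$ of $\Gal_{v_i}$, in which the second factor is the inertia group and the first is generated by a Frobenius element. Multiplying this Frobenius element by an element of inertia, we arrange that its image $\sigma_i$ in $\cG$ lies in $G'$. As $\sigma_i$ commutes with $\tau_i$, we have
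\begin{equation} \label{conjugation}
\tau\sigma_i\tau^{-1} = c_i\sigma_ic_i^{-1} .
\end{equation}

\section{The map $H^2(G) \ra H^2(G')$} \label{inflation}

We show that $G'$ agrees with $G$ to depth $n$. Base changes of degree $p$ that preserve a whole finite tower are constructed in \cite[Prop. 1]{ozaki} and \cite[Theorem 1]{hmr:ozaki}. Here only the quotient $G/D_nG$ is to be preserved.

\begin{lemma} \label{H1}
Inflation $H^1(G) \ra H^1(G')$ is an isomorphism, and $d(\cG) = d+1$.
\end{lemma}

\begin{proof}
We have $H^1(\cG) \simeq H^1(G')^{\langle \tau \rangle} \oplus \Fp$. The first summand contains $H^1(G)$, while $d(\cG) \leq d(G_S) = d+1$. Hence $d(\cG) = d+1$ and $H^1(G')^{\langle \tau \rangle} = H^1(G)$.

Suppose that $\psi \in H^1(G')$ is killed by $(\tau - 1)^2$. Then $(\tau - 1)\psi$ lies in $H^1(G)$. It vanishes on $\sigma_1,\ldots,\sigma_d$ by (\ref{conjugation}), and so it is zero by Lemma \ref{primes}(i). Thus the nilpotent operator $\tau - 1$ on $H^1(G')$ has the same kernel as its square, and must be zero.
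\end{proof}

\begin{lemma} \label{H2}
Inflation $H^2(G) \ra H^2(G')$ is injective on $W$.
\end{lemma}

\begin{proof}
Let $\widetilde{G}$ be the central extension of $G$ by $\Fp$ defined by $w \in W$. If $w$ inflates to zero, then $G' \ra G$ has a lift $\rho : G' \ra \widetilde{G}$. Since $\tau$ is trivial in $G$, the map $g \mapsto \rho(\tau g\tau^{-1})$ is a second lift, and it differs from $\rho$ by some $\psi \in H^1(G') = H^1(G)$.

The elements $\rho(c_i)$ are central, because $c_i \in N$. By (\ref{conjugation}), the two lifts agree on $\sigma_1,\ldots,\sigma_d$, so $\psi = 0$. We can therefore extend $\rho$ to a lift of $\cG \ra G$ by sending $\tau$ to $1$. It follows that $w$ inflates to zero in $H^2(G_S)$, and $w = 0$ by Lemma \ref{primes}(ii).
\end{proof}

Lift $\pi$ to a homomorphism $\pi' : F \ra G'$. By Lemma \ref{H1}, $\pi'$ is a minimal presentation. Its kernel $R'$ is contained in $R$.

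\begin{prop} \label{stable}
We have $R'F_n = RF_n$ and $N \con \pi'(F_n)$.
\end{prop}

\begin{proof}
Under (\ref{five term}), inflation from $G$ to $G'$ corresponds to restriction from $R$ to $R'$. Lemma \ref{H2} therefore says that a homomorphism $R/R^* \ra \Fp$ vanishing on both $R'$ and $R \cap F_n$ is zero. By Nakayama's Lemma, $R = R'(R \cap F_n)$. Both assertions follow, since $N = \pi'(R)$.
\end{proof}

\section{The relations of $G'$} \label{relations}

\subsection{Doubling the depth} \label{sec: doubling}

Let $\widetilde{F} \supseteq F$ be the free pro-$p$ group on $x_1,\ldots,x_d,y$. Extend $\pi'$ to a surjection $\widetilde{F} \ra \cG$ by sending $y$ to $\tau$, and let $\cR$ be the kernel. This presentation is minimal, by Lemma \ref{H1}. The next lemma is a variant of Koch's description of the relations of $G_S$ \cite[Ch. 11]{koch}.

\begin{lemma} \label{local relations}
Let $\tilde{\tau}_i,\tilde{\sigma}_i \in \widetilde{F}$ be any lifts of $\tau_i,\sigma_i$. Then $\cR$ is normally generated by the elements
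\begin{equation} \label{local list}
\tilde{\tau}_i^{\,p}, \quad [\tilde{\tau}_i,\tilde{\sigma}_i] \qquad (0 \leq i \leq s)
\end{equation}
and at most $b$ others.
\end{lemma}

\begin{proof}
Let $T \con H^2(\cG) = \Hom(\cR/\cR^*,\Fp)$ be the annihilator of the elements (\ref{local list}). We must show that $\dim T \leq b$. By Lemmas \ref{theta} and \ref{primes}(ii), it is enough to show that inflation embeds $T$ in $\Sh_S$.

Take $a \in T$, and let $\widetilde{\cG}$ be the corresponding central extension of $\cG$, namely the pushout of $\widetilde{F}/\cR^*$ along $a$. The images of $\tilde{\tau}_i$ and $\tilde{\sigma}_i$ in $\widetilde{\cG}$ commute, and the first has order $p$. Hence the map $\Z_p \times \Z/p \ra \cG$ of Section \ref{splittings} lifts to $\widetilde{\cG}$ for each $i$, and the inflation of $a$ lies in $\Sh_S$.

If this inflation is zero, then $G_S \ra \cG$ lifts to $\widetilde{\cG}$. Every preimage of $\tau_i$ in $\widetilde{\cG}$ has order $p$, since one of them does and the kernel is central of order $p$. The $p$-extension of $K$ cut out by the lift thus has ramification index $p$ at each $v_i$. It contains $K'^{(\infty)}$ and is unramified over $K'$, so it equals $K'^{(\infty)}$. The lift therefore factors through $\cG$, and $a = 0$.
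\end{proof}

The length of the list (\ref{local list}) grows with the degree of $K$. The point of the following proposition is that the bound it gives does not.

\begin{prop} \label{doubling}
Let $K$ be any number field, $F \ra G(K)$ a minimal presentation with kernel $R$, and $n \geq 2$. There are an admissible extension $K'/K$ of degree at most $p$, and a minimal presentation $F \ra G(K')$ with kernel $R'$, such that
\[ R'F_n = RF_n \qquad \text{and} \qquad \nu_{2n-1}(R') \leq p(\nu_n(R) + d + 1) .\]
\end{prop}

\begin{proof}
If (\ref{enough units}) fails, we take $K' = K$ and $R' = R$. Indeed, Lemma \ref{theta} then gives
\[ \nu_{2n-1}(R) \leq \dim H^2(G) \leq \dim V < b + 2d \leq p(b+d+1) .\]
Otherwise, we take the $K'$ and $R'$ constructed above. The equality $R'F_n = RF_n$ is in Proposition \ref{stable}.

Since $\tau$ acts trivially on $G'/N$ and $N \con \pi'(F_n)$, there are $f_j \in F_n$ such that
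\[ \tau\pi'(x_j)\tau^{-1} = \pi'(x_jf_j) .\]
Let $\varphi$ be the automorphism $x_j \mapsto x_jf_j$ of $F$. By Lemma \ref{automorphism}, we can form the group
\[ P = (F/F_{2n-1}) \rtimes \langle \bar{y} \rangle ,\]
in which $\bar{y}$ has order $p$ and acts as $\varphi$, and its subgroup
\[ P_0 = (F_n/F_{2n-1}) \times \langle \bar{y} \rangle \]
is elementary abelian.

The surjection $\widetilde{F} \ra \cG/D_{2n-1}G'$ factors as
\[ \widetilde{F} \ra P \ra (G'/D_{2n-1}G') \rtimes \langle \tau \rangle ,\]
where the first map sends $x_j$ to its class and $y$ to $\bar{y}$. The second map has kernel $R'F_{2n-1}/F_{2n-1}$. The image of $\cR$ in $P$ lies in this kernel, and is equal to it because $R' \con \cR$.

We now choose the lifts in Lemma \ref{local relations}. Since $\tau_i = c_i^{-1}\tau$ with $c_i \in N$, we may take $\tilde{\tau}_i \in F_ny$ for every $i$. For $i > d$, Lemma \ref{primes}(i) gives $\sigma_i \in \pi'(F_n)N = \pi'(F_n)$, so we may take $\tilde{\sigma}_i \in F_n$. All these lifts map into $P_0$. Hence every element of (\ref{local list}) becomes trivial in $P$, except possibly the commutators with $0 \leq i \leq d$.

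It follows that $R'F_{2n-1}/F_{2n-1}$ is normally generated in $P$ by at most $b + d + 1$ elements. Their conjugates under the $p$ powers of $\bar{y}$ generate it as a normal subgroup of $F/F_{2n-1}$.
\end{proof}

\begin{remark}
Kim \cite[Section 5]{kim} also treats a whole elementary abelian layer with one base change of degree $p$, for odd $p$. There the new tower group is prescribed exactly and is finite, and the field must have many units compared with the dimension of the layer. Proposition \ref{doubling} does not identify the new group, but it makes no demand on the field.
\end{remark}

\subsection{The perturbation theorem}

\begin{theorem} \label{main}
Let $k$ be a number field of class number prime to $p$. Let $r_1,\ldots,r_m \in F_2$, where $m \geq 0$, and let $0 < t < 1$ and $\eps > 0$. There are infinitely many admissible extensions $K/k$ such that $G(K)$ is isomorphic to a $(t,\eps)$-perturbation of $\langle x_1,\ldots,x_d \mid r_1,\ldots,r_m \rangle$.
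\end{theorem}

\begin{proof}
Let $R$ be the normal closure of the $r_j$, and put $C = m + 2d + 2$. For $n \geq 2$, set $n_i = 2^i(n-1) + 1$, so that $n_0 = n$ and $n_{i+1} = 2n_i - 1$. The series $\sum_i p^{i+1}t^{n_i}$ converges, and its sum tends to $0$ as $n \ra \infty$. Fix $n$ such that
\begin{equation} \label{choice of n}
mt^n + C\sum_{i \geq 0} p^{i+1}t^{n_i} < \eps/2 .
\end{equation}

Put $R_0 = RF_n$. By Theorem \ref{ozaki}, there is an admissible extension $K_0/k$ with $G(K_0) \simeq F/R_0$. Apply Proposition \ref{doubling} at the depths $n_0,n_1,\ldots$ in succession. We obtain admissible extensions $K_0 \con K_1 \con \cdots$ with $[K_i:K_0] \leq p^i$, and minimal presentations $G(K_i) \simeq F/R_i$ with $R_{i+1}F_{n_i} = R_iF_{n_i}$. The numbers $b_i = \nu_{n_i}(R_i)$ satisfy $b_0 \leq m$ and
\[ b_{i+1} + 2d + 2 \leq p(b_i + d + 1) + 2d + 2 \leq p(b_i + 2d + 2) ,\]
so $b_i \leq Cp^i$.

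For $i \leq l$ we have $R_lF_{n_i} = R_iF_{n_i}$. Therefore $R_lF_n = RF_n$ and $\nu_{n_i}(R_l) = b_i$. In addition, Lemma \ref{theta} and (\ref{dim V}) give
\[ \nu_\infty(R_l) = \dim H^2(G(K_l)) \leq d + p^l[K_0:\Q] .\]
By Lemma \ref{adapted}, $G(K_l)$ has a presentation of the form (\ref{perturbed}) in which
\[ \sum_{j=1}^M t^{\deg u_j} \leq mt^n + C\sum_{i=0}^{l-1} p^{i+1}t^{n_i} + \left(d + p^l[K_0:\Q]\right)t^{n_l} .\]
The last term is the only one that depends on $K_0$, and it tends to $0$ as $l \ra \infty$. In view of (\ref{choice of n}), we may take $K = K_l$ for any large $l$.

There are infinitely many choices of $K_0$, and a number field has only finitely many subfields, so we obtain infinitely many $K$.
\end{proof}

\section{Corollaries} \label{cors}

We apply Theorem \ref{main} with $k = \Q$, so that all the fields produced are totally real. The same proofs give admissible extensions of any $k$ of class number prime to $p$.

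\begin{cor} \label{approximation}
Let $\Gamma$ be a finitely presented, virtually Golod--Shafarevich pro-$p$ group, and let $n \geq 2$. There are infinitely many totally real fields $K$ such that $G(K)$ is virtually Golod--Shafarevich, hence infinite, and
\[ G(K)/D_nG(K) \simeq \Gamma/D_n\Gamma .\]
\end{cor}

\begin{proof}
Take a finite minimal presentation of $\Gamma$, and let $t$ and $\eps$ be as in Lemma \ref{open}. We may assume that $\eps \leq t^n$, so that (\ref{weight}) forces every $u_j$ into $F_n$. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
It is not enough to assume that $\Gamma$ is infinite, as the example $\Gamma = \Z_p$ shows. According to the virtual Golod--Shafarevich conjecture (see Boston \cite{boston}), every infinite group $G(K)$ has an open Golod--Shafarevich subgroup. Since $G(K)$ is finitely presented, the conjecture would imply that Corollary \ref{approximation} produces every group $G(K)/D_nG(K)$ that comes from an infinite tower. We make no use of the conjecture.
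\end{remark}

\begin{cor} \label{derived}
Let $\Gamma$ be as in Corollary \ref{approximation}, and suppose that $\Gamma/\Gamma^{(i)}$ is finite. There are infinitely many totally real fields $K$ with infinite $p$-class field tower such that $\Gal(K^{(i)}/K) \simeq \Gamma/\Gamma^{(i)}$.
\end{cor}

\begin{proof}
Put $Q = \Gamma/\Gamma^{(i)}$ and $q = |Q|$. Take $K$ as in Corollary \ref{approximation} with $n = 2q$, and put $Q' = G(K)/G(K)^{(i)} = \Gal(K^{(i)}/K)$. Then $Q'/D_nQ' \simeq Q/D_nQ$, and $D_nQ = 1$ by Lemma \ref{compare}. Thus $D_nQ'$ has index $q$ in $Q'$. By Lemma \ref{compare} again, $D_nQ' = D_{2q}Q'$ is contained in its own Frattini subgroup, so it is trivial.
\end{proof}

\begin{cor} \label{classification}
For a finite abelian $p$-group $A$, the following are equivalent:
\begin{enumerate}
\item[(i)] some number field with $p$-class group $A$ has an infinite $p$-class field tower;
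\item[(ii)] infinitely many totally real fields with $p$-class group $A$ have an infinite $p$-class field tower;
\item[(iii)] $A$ is neither cyclic nor isomorphic to $(\Z/2)^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (ii) implies (i). A pro-$p$ group with cyclic abelianization is abelian. By Taussky's theorem \cite{taussky}, a finite $2$-group with abelianization $(\Z/2)^2$ has cyclic commutator subgroup. So if (iii) fails, any $K$ with $p$-class group $A$ has $K^{(\infty)} = K^{(2)}$, a finite extension of $K$. Thus (i) implies (iii).

Assume (iii), and write $A = \bigoplus_{j=1}^d \Z/q_j$ with each $q_j > 1$. Let
\[ \Gamma = \langle x_1,\ldots,x_d \mid x_1^{q_1},\ldots,x_d^{q_d} \rangle ,\]
a group with abelianization $A$. The kernel $E$ of $F \ra A$ is free of rank $g = 1 + |A|(d-1)$, by Schreier's formula. Since $x_j$ centralizes $x_j^{q_j}$, the conjugates of $x_j^{q_j}$ in $F$ fall into at most $|A|/q_j$ classes under conjugation by $E$. Hence $\Gamma^{(1)}$ has a presentation with $g$ generators and at most $h = \sum_j |A|/q_j$ relators, and
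\[ g - h = 1 + |A|\Bigl(\sum_{j=1}^d \Bigl(1 - \frac{1}{q_j}\Bigr) - 1\Bigr) .\]
Condition (iii) says that $d \geq 3$, or that $d = 2$ and $(q_1,q_2) \neq (2,2)$. In either case $\sum_j (1 - 1/q_j) > 1$, so the integer $g - h$ is at least $2$. Every relator has degree at least $1$, and $1 - gt + ht < 0$ at $t = 3/4$. The open subgroup $\Gamma^{(1)}$ is therefore Golod--Shafarevich, and (ii) follows from Corollary \ref{derived} with $i = 1$.
\end{proof}

We can now list all the lengths that a tower with given first step can have. The \emph{length} of the tower is the least $i \leq \infty$ for which $K^{(i)} = K^{(\infty)}$.

\begin{cor} \label{lengths}
Let $A$ be a non-trivial finite abelian $p$-group. As $K$ runs through the number fields with $p$-class group $A$, the set of lengths of the $p$-class field tower of $K$ is $\{1\}$ if $A$ is cyclic, $\{1,2\}$ if $A \simeq (\Z/2)^2$, and $\{1,2,3,\ldots\} \cup \{\infty\}$ otherwise.
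\end{cor}

\begin{proof}
In the first two cases, we saw the upper bounds in the proof of Corollary \ref{classification}. The listed values occur by Theorem \ref{ozaki}, applied to $A$ and to the quaternion group of order $8$. In the remaining case, Corollary \ref{classification} provides a field $K$ with $p$-class group $A$ and infinite tower. For each $i \geq 1$, the finite $p$-group $\Gal(K^{(i)}/K)$ has abelianization $A$ and derived length $i$, and Theorem \ref{ozaki} realizes it as a tower group.
\end{proof}

\begin{remark}
The finite values in Corollary \ref{lengths} can also be obtained by combining Ozaki's theorem with the groups of Hobby and Serre. What is new is the value $\infty$. The fields we construct have large degree, and the method does not address the corresponding problem for fields of a fixed degree.
\end{remark}

\end{document}
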